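\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\Aff}{{\mathbb{A}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\ft}{{\mathfrak{t}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\CH}{{\operatorname{CH}}}
\newcommand{\HH}{{\operatorname{H}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\Sp}{{\operatorname{Sp}}}
\newcommand{\SO}{{\operatorname{SO}}}
\newcommand{\OO}{{\operatorname{O}}}
\newcommand{\git}{/\!\!/}
\newcommand{\la}{\lambda}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture A}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Double Cosets of Reductive Subgroups]
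{Double Cosets of Reductive Subgroups in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that if $H$ and $K$ are reductive subgroups of a connected reductive
algebraic group $G$, then the generic double coset $HgK$ is closed. This
extends a theorem of Luna from characteristic zero to all characteristics.
It follows that there is a dense double coset only when $G=HK$, which settles
the double coset density problem for reductive subgroups. We also show that
the generic intersection $H\cap gKg^{-1}$ is reductive, and we determine its
rank and Weyl group by a rule which does not involve the characteristic.
There are applications to stable actions, to tuples of semisimple conjugacy
classes, to base sizes and to finite groups of Lie type. The main tool is that
an affine variety with a reductive group action has the same \'etale cohomology
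as the closure of the union of its closed orbits.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction} \label{sec:intro}

The papers \cite{Br0,Br1,Br2} of Brundan are concerned with the following
statement, which in characteristic $0$ is a consequence of a theorem of
Luna \cite{Lu}:

\begin{conj}[Double coset density]
 If $H$ and $K$ are reductive subgroups of a connected reductive algebraic
 group $G$, then either $G=HK$ or no $(H,K)$-double coset is dense in $G$.
\end{conj}

Here and below we work over an algebraically closed field $k$ of characteristic
$p\ge0$. Subgroups are closed and reduced, and a reductive group need not be
connected. A property holds for \emph{generic} $g$ if it holds on a dense open
set.

Brundan established Conjecture A for a large class of subgroups, which includes
the Levi subgroups and the reductive maximal connected subgroups, by treating
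the simple groups type by type. Guralnick, Malle and Tiep
\cite[\S\S5, 6]{GMT} found all pairs of centralizers in a simple algebraic
group which have a dense double coset. The reductive case of their result is
what allows them to show that, in a finite simple group of Lie type, a product
of two nontrivial semisimple classes is never a single class.

What Luna proved for $p=0$ is stronger than Conjecture A: generic double cosets
are closed. His argument uses an invariant quadratic form on a slice to a
closed orbit, and for $p>0$ neither the form nor the slice need exist.
For arbitrary $p$, Bate, Geranios and Martin \cite{BGM} showed that $HgK$ is
closed for generic $g$ if and only if $H\cap gKg^{-1}$ is reductive for
generic~$g$. Our main result is that both conditions always hold.

\begin{thm}   \label{thm:main}
 Let $H$ and $K$ be reductive subgroups of a connected reductive group $G$ in
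 characteristic $p\ge0$. For generic $g\in G$, the double coset $HgK$ is
 closed and $H\cap gKg^{-1}$ is reductive. The smallest codimension $d(H,K)$
 of a double coset equals the Krull dimension of $k[G]^{H\times K}$.
\end{thm}

No separability or complete reducibility is assumed, and the subgroups need
not lift to characteristic $0$. Conjecture A follows in a stronger form:

\begin{cor}   \label{cor:dense}
 For $G,H,K$ as above, the following are equivalent.
 \begin{enumerate}[\rm(i)]
  \item $G=HK$.
  \item There are only finitely many $(H,K)$-double cosets in $G$.
  \item Some $(H,K)$-double coset is dense in $G$.
  \item Every regular function on $G$ which is constant on the double cosets
   is constant.
 \end{enumerate}
\end{cor}

Factorizations of simple algebraic groups were classified by Liebeck, Saxl and
Seitz \cite{LSS}, so their lists now also answer the density question for
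reductive subgroups. For instance, if $G$ is simple of exceptional type and
two proper reductive subgroups have a dense double coset, then
$(G,p)=(G_2,3)$ or $(F_4,2)$.

We can also say what the generic intersection is. After conjugating $H$ and
$K$, choose maximal tori $T_H$ of $H$ and $T_K$ of $K$ inside a maximal torus
$T$ of $G$. Let $\ft_H,\ft_K\subseteq\ft$ be the rational cocharacter spaces.
By the \emph{Weyl data} of $(G,H,K)$ we mean these three spaces, the two
inclusions, and the Weyl groups $W_H,W_K,W$ of $H^\circ,K^\circ,G$ acting on
them.

\begin{thm}   \label{thm:weyl}
 For generic $g\in G$, the rank, the dimension and the Weyl group of
 $(H\cap gKg^{-1})^\circ$ depend only on the Weyl data of $(G,H,K)$. In
 particular the Weyl data determine $d(H,K)$ and decide whether $G=HK$,
 whatever the characteristic.
\end{thm}

The explicit rule, which is a computation in the Chow rings of flag varieties,
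is Theorem~\ref{thm:rule}. It implies that connected base sizes for reductive
subgroups, studied in \cite{BGS}, are likewise determined by Weyl data; see
Corollary~\ref{cor:bases}.

An action on an irreducible affine variety is called \emph{stable} if the
generic orbit is closed. The next result is known for $p=0$ (see
\cite{Lu,Vi}).

\begin{thm}   \label{thm:restrict}
 If a reductive group acts stably on an irreducible affine variety, then so
 does each of its reductive subgroups.
\end{thm}

For conjugacy classes we obtain:

\begin{cor}   \label{cor:classes}
 Let $C_1,\ldots,C_m$ be semisimple conjugacy classes of a connected reductive
 group $G$. For generic $(x_1,\ldots,x_m)\in C_1\times\cdots\times C_m$, the
 closure of $\langle x_1,\ldots,x_m\rangle$ is $G$-completely reducible and
 has reductive centralizer.
\end{cor}

For finite groups there is a bound which is uniform in the subgroups:

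\begin{cor}   \label{cor:finite}
 Let $G$ be connected reductive of rank $r$ over $\FF_q$, and let $H,K$ be
 connected reductive subgroups defined over $\FF_q$ with $G\ne HK$. Then
 $d(H,K)\ge1$, and for all $g\in G(\FF_q)$,
 $$|H(\FF_q)\,g\,K(\FF_q)|\le
   q^{-d(H,K)}\Big(\frac{q+1}{q-1}\Big)^{2r}|G(\FF_q)|.$$
\end{cor}

All of this rests on one general statement. We write $\HH^i(X)$ for \'etale
cohomology (without supports) with coefficients in $\Lambda=\ZZ/\ell^n$, where
$\ell\ne p$ is a prime and $n\ge1$.

\begin{thm}   \label{thm:retract}
 Let a reductive group $\Gamma$ act on an affine variety $X$, and let $Z$ be a
 closed $\Gamma$-stable subset containing all closed orbits. Then the
 restriction map $\HH^i(X)\to\HH^i(Z)$ is an isomorphism for all $i$.
\end{thm}

A connected reductive group $G$ has nonzero cohomology in degree $\dim G$,
while an affine variety of smaller dimension has none. So the closed double
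cosets cannot all lie in a proper closed subset, and this is the heart of
Theorem~\ref{thm:main}.

Over the complex numbers, Theorem~\ref{thm:retract} follows from the
deformation retraction of $X$ onto its Kempf--Ness set, due to Neeman
\cite{Ne} and Schwarz \cite{Sch}. We replace their gradient flow by Kempf's
optimal cocharacters \cite{Ke}, which we organize into a stratification in the
manner of Hesselink \cite{He} and Kirwan \cite{Ki}.

\medskip
Theorem~\ref{thm:retract} is proved in Section~\ref{sec:coh}. In
Section~\ref{sec:closed} we deduce Theorems~\ref{thm:main}
and~\ref{thm:restrict} and Corollary~\ref{cor:dense}.
Section~\ref{sec:generic} determines the generic intersection and proves
Theorem~\ref{thm:weyl}. The applications to bases, conjugacy classes and finite
groups are in Section~\ref{sec:appl}. We close with some examples, two of which
show that hypotheses cannot be dropped.

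%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cohomology and closed orbits}   \label{sec:coh}

Varieties are not assumed to be irreducible. For a closed subset $Y$ of $X$
with open complement $j\colon U\to X$, put
$\HH^i(X,Y)=\HH^i(X,j_!\Lambda)$. By the long exact sequence, all of these
groups vanish if and only if $\HH^*(X)\to\HH^*(Y)$ is an isomorphism. Besides
the Mayer--Vietoris and Gysin sequences, we use three standard facts (see
\cite[Chapter~VI]{Mi}).

\begin{enumerate}[\rm(C1)]
 \item (Artin) If $X$ is affine, then $\HH^i(X)=0$ for $i>\dim X$.
 \item Pullback gives $\HH^*(X)\cong\HH^*(\Aff^1\times X)$. Hence for a
  morphism $h\colon\Aff^1\times X\to X'$, the maps $h(0,\cdot)$ and
  $h(1,\cdot)$ agree on cohomology.
 \item If $\varphi\colon\tilde X\to X$ is proper, and bijective over
  $X\setminus Y$, then $\HH^*(X,Y)\cong\HH^*(\tilde X,\varphi^{-1}(Y))$.
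\end{enumerate}

No separability is needed in (C3). Indeed, by proper base change the map
$j_!\Lambda\to R\varphi_*\varphi^*j_!\Lambda$ of constructible complexes is an
isomorphism at each closed point.

\subsection{Optimal cocharacters}
Let $\Gamma$ be a connected reductive group. For a cocharacter $\la$ of
$\Gamma$, let $P_\Gamma(\la)$ be the parabolic subgroup of all $\gamma$ for
which $\lim_{t\to0}\la(t)\gamma\la(t)^{-1}$ exists. Fix a conjugation invariant
norm on cocharacters, coming from an integral positive definite form on the
cocharacter group of a maximal torus which is invariant under the Weyl group.

Let $X$ and $Z$ be as in Theorem~\ref{thm:retract}. Embed $X$ as a closed
stable subset of a $\Gamma$-module $V_0$. The ideal of $Z$ is generated by a
finite-dimensional submodule of $k[X]$. If $V$ denotes its dual, we get an
equivariant morphism $f\colon X\to V$ with $f^{-1}(0)=Z$.

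Let $x\in X\setminus Z$. Call $\la$ \emph{admissible} for $x$ if
$\lim_{t\to0}\la(t)x$ exists, and in that case let $a_x(\la)\ge0$ be the least
weight of $\la$ occurring in $f(x)$. The closure of $\Gamma x$ contains a closed
orbit, so it meets $Z$. Therefore the following result applies.

\begin{thm}[Kempf {\cite[Thm.~3.4]{Ke}}]   \label{thm:kempf}
 The function $a_x(\la)/\|\la\|$ attains a positive maximum on the nontrivial
 admissible cocharacters. The indivisible cocharacters at which the maximum is
 attained all define the same parabolic subgroup $P(x)$, and every maximal
 torus of $P(x)$ contains exactly one of them.
\end{thm}

These cocharacters are called \emph{optimal} for $x$. They are conjugate to one
another. The \emph{type} of $x$ is the conjugacy class of the pair
$(\la,a_x(\la))$, with $\la$ optimal.

There are only finitely many types. To see this, conjugate $x$ so that a fixed
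maximal torus $T$ contains an optimal cocharacter $\la$. Then $\la$ is the only
indivisible cocharacter of $T$ maximizing $a_x(\la)/\|\la\|$ among the
admissible cocharacters of $T$. This maximization problem depends only on the
sets of $T$-weights occurring in $x\in V_0$ and in $f(x)\in V$, and there are
finitely many such sets.

For a cocharacter $\la$ and an integer $m\ge1$, put
$$X(\la,m)=\{x\in X\mid x\in (V_0)_{\ge0},\ f(x)\in V_{\ge m}\},$$
where the subscripts indicate sums of weight spaces for $\la$. This set is
closed and stable under $P=P_\Gamma(\la)$. Hence
$$\tilde X(\la,m)=\{(\gamma P,x)\in\Gamma/P\times X\mid
   \gamma^{-1}x\in X(\la,m)\}$$
is closed in $\Gamma/P\times X$. Its projection to $X$ is proper, with image
$\Gamma\cdot X(\la,m)$.

Let $(\la_1,m_1),\ldots,(\la_s,m_s)$ represent the types, numbered so that the
ratios $c_i=m_i/\|\la_i\|$ satisfy $c_1\ge\dots\ge c_s$. Put
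$$X_0=Z,\qquad X_i=X_{i-1}\cup\Gamma\cdot X(\la_i,m_i).$$
These are closed $\Gamma$-stable sets. The points of the $i$th type lie in
$X_i$, so $X_s=X$.

\begin{lem}   \label{lem:bij}
 The projection $\varphi\colon\tilde X(\la_i,m_i)\to X_i$ is bijective over
 $X_i\setminus X_{i-1}$.
\end{lem}

\begin{proof}
Let $x\in X_i\setminus X_{i-1}$. By definition there is $\gamma$ with
$\gamma^{-1}x\in X(\la_i,m_i)$. For any such $\gamma$, the cocharacter
$\la=\gamma\la_i\gamma^{-1}$ is admissible for $x$ and $a_x(\la)\ge m_i$. If
$x$ has the $j$th type, then $j\ge i$ because $x\notin X_{i-1}$. Thus
$$c_i\ge c_j\ge a_x(\la)/\|\la\|\ge c_i,$$
and $\la$ is optimal for $x$. So $\gamma P_\Gamma(\la_i)\gamma^{-1}=P(x)$.
Parabolic subgroups are self-normalizing, so this determines the coset
$\gamma P_\Gamma(\la_i)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:retract}}
An orbit $\Gamma x$ is closed if and only if $\Gamma^\circ x$ is closed, so we
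may take $\Gamma$ to be connected. It is enough to prove that
$\HH^*(X_i,X_{i-1})=0$ for each $i$. Write $\la=\la_i$, $P=P_\Gamma(\la)$,
$\tilde X=\tilde X(\la,m_i)$ and $\tilde X'=\varphi^{-1}(X_{i-1})$. By
Lemma~\ref{lem:bij} and (C3), we have to show that
$\HH^*(\tilde X,\tilde X')=0$.

Put $Y=X(\la,m_i)$ and $Y'=Y\cap X_{i-1}$. As $Y$ is closed in $(V_0)_{\ge0}$,
the map $(t,y)\mapsto\la(t)y$ extends to a morphism
$$h\colon\Aff^1\times Y\to Y.$$
Here $h(1,\cdot)$ is the identity and $h(0,\cdot)$ is a retraction onto the
fixed point set $Y_0$ of $\la$ in $Y$. Since $m_i\ge1$, the map $f$ vanishes
on $Y_0$. So $Y_0\subseteq Z$, and therefore $Y_0\subseteq Y'$. The set $Y'$ is
closed and stable under $\la$, so $h$ maps $\Aff^1\times Y'$ into $Y'$.

Let $O$ be any variety. By (C2), restriction to $O\times Y_0$ is an isomorphism
on the cohomology of both $O\times Y$ and $O\times Y'$. Hence
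\begin{equation}   \label{eq:local}
  \HH^*(O\times Y,\,O\times Y')=0.
\end{equation}

Now $\Gamma/P$ is covered by finitely many translates of the big cell, and
$\Gamma\to\Gamma/P$ has a section over each of them. If $O$ is an intersection
of members of this cover, a section identifies the part of
$(\tilde X,\tilde X')$ over $O$ with $(O\times Y,O\times Y')$. So
$\HH^*(\tilde X,\tilde X')=0$ by \eqref{eq:local} and the Mayer--Vietoris
sequence. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Closed double cosets}   \label{sec:closed}

Let a reductive group $\Gamma$ act on an affine variety $X$, with quotient map
$\pi\colon X\to X\git\Gamma=\operatorname{Spec}k[X]^\Gamma$. In every
characteristic, $\pi$ is surjective, sends disjoint closed stable sets to
disjoint closed sets, and has exactly one closed orbit in each fibre
\cite{MFK}. Moreover, points of closed orbits have reductive stabilizers
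\cite{Ri}. The following consequence is well known.

\begin{lem}   \label{lem:open}
 Suppose that $X$ is irreducible and that the union of the closed orbits is
 dense. Then the action is stable, and $\dim X\git\Gamma$ is the smallest
 codimension of an orbit.
\end{lem}

\begin{proof}
Let $U$ be the open set of points whose orbit has maximal dimension. It contains
a closed orbit, so $\pi(X\setminus U)$ is a proper closed subset of
$X\git\Gamma$. A fibre of $\pi$ over a point outside this subset lies in $U$.
All orbits in it have the same dimension, so they are closed, and the fibre is
a single orbit.
\end{proof}

\begin{prop}   \label{prop:top}
 Let $X$ be an irreducible affine variety with $\HH^{\dim X}(X)\ne0$. Then
 every action of a reductive group on $X$ is stable.
\end{prop}

\begin{proof}
Let $Z$ be the closure of the union of the closed orbits. Then
$\HH^{\dim X}(Z)\ne0$ by Theorem~\ref{thm:retract}. As $Z$ is affine, (C1)
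gives $\dim Z\ge\dim X$. So $Z=X$, and Lemma~\ref{lem:open} applies.
\end{proof}

We include a proof of the next standard fact.

\begin{lem}   \label{lem:HG}
 If $G$ is connected reductive, then $\HH^{\dim G}(G)\cong\Lambda$.
\end{lem}

\begin{proof}
Let $B=TU$ be a Borel subgroup, $r=\dim T$ and $N=\dim G/B$, so that
$\dim G=2N+r$. The top nonzero cohomology group of the smooth projective
variety $G/B$ is $\HH^{2N}(G/B)\cong\Lambda$. For a $\mathbb{G}_m$-torsor
$E\to Y$ we have the Gysin sequence
$$\HH^{i}(Y)\to\HH^{i}(E)\to\HH^{i-1}(Y)\to\HH^{i+1}(Y).$$
So $E$ has the same top nonzero cohomology group as $Y$, one degree higher.
Since $G/U\to G/B$ is a tower of $r$ such torsors,
$\HH^{2N+r}(G/U)\cong\Lambda$. Finally $G\to G/U$ is a Zariski locally trivial
bundle of affine spaces, so it is an isomorphism on cohomology by (C2) and
Mayer--Vietoris.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
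Let $H\times K$ act on $G$ by $(x,y)\cdot g=xgy^{-1}$. The orbits are the double
cosets, and the stabilizer of $g$ is isomorphic to $H\cap gKg^{-1}$. The action
is stable by Proposition~\ref{prop:top} and Lemma~\ref{lem:HG}. So the generic
stabilizer is reductive, and the last assertion follows from
Lemma~\ref{lem:open}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Since $G$ is irreducible, each of (i), (ii), (iii) implies the next condition.
If (iv) holds, then $G\git(H\times K)$ is a point, so there is only one closed
double coset. By Theorem~\ref{thm:main} it is dense. Hence it is all of $G$,
and $G=HK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:restrict}]
Let $G$ act stably on $X$ and let $H\le G$ be reductive. We may replace both
groups by their identity components. Let $Gx$ be a closed orbit, so that the
stabilizer $K$ of $x$ is reductive. The orbit map $G\to Gx$ is open and
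surjective. Hence whenever $HgK$ is closed in $G$, the orbit $Hgx$ is closed in
$Gx$, and so in $X$. By Theorem~\ref{thm:main} such orbits are dense in $Gx$.
The closed $G$-orbits are dense in $X$, so the closed $H$-orbits are dense too.
Now apply Lemma~\ref{lem:open}.
\end{proof}

In particular, Luna's theorem on orthogonal modules \cite{Lu} holds in all
characteristics, in the following form.

\begin{cor}   \label{cor:orth}
 Let $H$ be reductive and let $V$ be an $H$-module with an invariant quadratic
 form $Q$ whose associated bilinear form is nondegenerate. Then $H$ acts stably
 on $V$. In particular, $H$ acts stably on $M\oplus M^*$ for every
 finite-dimensional $H$-module $M$.
\end{cor}

\begin{proof}
By Witt's theorem, each level set $Q=c$ with $c\ne0$ is an orbit of $\OO(V)$.
So $\OO(V)$ acts stably, and Theorem~\ref{thm:restrict} applies to the image of
$H$. On $M\oplus M^*$ take $Q(v,\xi)=\xi(v)$.
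\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Generic intersections}   \label{sec:generic}

Theorem~\ref{thm:weyl} concerns only the identity components of $H$ and $K$, so
in this section both are connected. Let $T_H,T_K\le T$ be as in the
introduction, and put $\Gamma=H\times K$. Write $Y(A)$ for the cocharacter
group of a torus $A$. For $g\in G$ let $S_g\le\Gamma$ be the identity component
of the stabilizer of $g$, so that $S_g\cong(H\cap gKg^{-1})^\circ$.

For a cocharacter $\la$ of a connected reductive group $L$, put
$$n_L(\la)=\dim L/P_L(\la)=\tfrac12\dim L/C_L(\la).$$
This is the number of reflections in the Weyl group of $L$ which do not fix
$\la$.

\subsection{A set of cocharacters}
Let $\la\in Y(T_H)$ and $\mu\in Y(T_K)$ be conjugate in $G$, that is,
$\mu\in W\la$. Let $\cF\cong G/P_G(\la)$ be the variety of $G$-conjugates of
$P_G(\la)$. Denote by $\cF_H(\la)$ the $H$-orbit of $P_G(\la)$ in $\cF$, and by
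$\cF_K(\mu)$ the $K$-orbit of $P_G(\mu)$. These are bijective images of
$H/P_H(\la)$ and $K/P_K(\mu)$, so they are closed and irreducible. Define
$$\Sigma=\{(\la,\mu)\in Y(T_H)\times Y(T_K)\mid \mu\in W\la,\
   [\cF_H(\la)]\cdot[\cF_K(\mu)]\ne0\},$$
where the product is taken in the rational Chow ring $\CH^*(\cF)_\QQ$.
Membership in $\Sigma$ depends only on the ray spanned by $(\la,\mu)$.

\begin{lem}   \label{lem:sigma}
 The cone $\QQ_{>0}\Sigma\subseteq\ft_H\times\ft_K$ is determined by the Weyl
 data.
\end{lem}

\begin{proof}
Let $R_G$ be the algebra of polynomial functions on $\ft$ modulo the ideal
generated by the $W$-invariants of positive degree, and define $R_H$, $R_K$ in
the same way. In every characteristic, Chern classes of line bundles identify
$\CH^*(G/B)_\QQ$ with $R_G$, and $\CH^*(G/P_G(\la))_\QQ$ with the subalgebra
fixed by the stabilizer of $\la$ in $W$ (see \cite{De}).

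Choose a cocharacter $\la'$ of $T_H$ which is regular for $H$ and has direction
close to that of $\la$ (any regular one if $\la=0$). Then $B_H=P_H(\la')$ is a
Borel subgroup of $H$ in $P_H(\la)$. It lies in every Borel subgroup $B$ of $G$
with $T\le B\le P_G(\la')$, and $P_G(\la')\le P_G(\la)$. Restricting line
bundles from $G/B$ to $H/B_H$, we see that pullback along
$$\iota\colon H/P_H(\la)\to G/P_G(\la)$$
is given by restriction of polynomial functions from $\ft$ to $\ft_H$.

Let $n=n_H(\la)$. The class $\iota_*[H/P_H(\la)]$ is a positive multiple of
$[\cF_H(\la)]$. By the projection formula, the classes of codimension $n$
orthogonal to $[\cF_H(\la)]$ are exactly those in the kernel of $\iota^*$. By
Poincar\'e duality this determines $[\cF_H(\la)]$ up to a nonzero scalar. The
same applies to $K$ and $\mu$. The two descriptions of $\CH^*(\cF)_\QQ$ are
identified by any $w\in W$ with $w\la=\mu$. So the Weyl data decide whether the
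product vanishes.
\end{proof}

\begin{lem}   \label{lem:occurs}
 There is a dense open $\Gamma$-stable subset $G_0$ of $G$, consisting of
 closed double cosets, with the following property. If $g\in G_0$, then a
 cocharacter of $T_H\times T_K$ is $\Gamma$-conjugate to a cocharacter of $S_g$
 if and only if it lies in $\Sigma$.
\end{lem}

\begin{proof}
Let $\la,\mu$ be conjugate in $G$, and consider
$$I(g)=\cF_H(\la)\cap g\cF_K(\mu).$$
Whether $I(g)$ is empty depends only on $HgK$. Translation by $g$ does not
change classes in the Chow ring. So if $(\la,\mu)\in\Sigma$, then $I(g)$ is
nonempty for all $g$.

By Kleiman's theorem \cite[Thm.~2(i)]{Kl}, which is valid in every
characteristic, $I(g)$ is empty or of the expected pure dimension for generic
$g$. In the second case the product of the two classes is a nonzero effective
cycle, and so is nonzero in $\CH^*(\cF)_\QQ$. Thus if
$(\la,\mu)\notin\Sigma$, then $I(g)$ is empty for generic $g$.

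Only finitely many pairs $(P_G(\la),P_G(\mu))$ occur, as both subgroups contain
$T$. Using Theorem~\ref{thm:main}, we can therefore choose a dense open union
$G_0$ of closed double cosets on which $I(g)$ is empty for all conjugate pairs
$(\la,\mu)\notin\Sigma$.

Let $g\in G_0$. Suppose that $(\la,\mu)$ is conjugate to a cocharacter of $S_g$.
Then it fixes some $g'\in HgK$, that is, $\la=g'\mu g'^{-1}$. So $\la$ and $\mu$
are conjugate in $G$ and $P_G(\la)\in I(g')$. Hence $(\la,\mu)\in\Sigma$.

Conversely let $(\la,\mu)\in\Sigma$. As $I(g)$ is nonempty, some $g'\in HgK$
satisfies $P_G(\la)=P_G(g'\mu g'^{-1})$. Conjugate cocharacters which define the
same parabolic subgroup are conjugate under its unipotent radical. So
$g'=ug_0$, with $u$ in the unipotent radical of $P_G(\la)$ and
$g_0\mu g_0^{-1}=\la$. Then
$$\la(t)\,g'\mu(t)^{-1}=\la(t)u\la(t)^{-1}g_0\longrightarrow g_0
  \qquad(t\to0).$$
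Since $HgK$ is closed, it contains $g_0$. As $(\la,\mu)$ fixes $g_0$, it is
conjugate to a cocharacter of $S_g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weyl}}
We prove the following more precise statement.

\begin{thm}   \label{thm:rule}
 There is a torus $A\le T_H\times T_K$ with
 $$\Sigma=\bigcup_{w\in W_H\times W_K}w\,Y(A)$$
 such that, for generic $g\in G$, the group $S=S_g$ is reductive and has the
 following properties.
 \begin{enumerate}[\rm(a)]
  \item The maximal tori of $S$ are $\Gamma$-conjugate to $A$.
  \item Every cocharacter $\nu=(\la,\mu)$ of $S$ satisfies
   $$n_S(\nu)=n_H(\la)+n_K(\mu)-n_G(\la).$$
 \end{enumerate}
\end{thm}

\begin{proof}
For $g\in G_0$ the group $S_g$ is reductive. Conjugate one of its maximal tori
to a torus $A_g\le T_H\times T_K$. Cocharacters of $T_H\times T_K$ which are
conjugate in $\Gamma$ are conjugate under $W_H\times W_K$. So by
Lemma~\ref{lem:occurs}, $\Sigma$ is the union of the translates $w\,Y(A_g)$.
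These are finitely many saturated sublattices of the same rank, so they are the
maximal subgroups of $Y(T_H\times T_K)$ contained in $\Sigma$. Hence $A_g$ is
independent of $g\in G_0$ up to $W_H\times W_K$. This gives $A$ and proves (a).

For $\nu=(\la,\mu)\in Y(A)$, let $G^\nu$ be the set of fixed points of $\nu$ in
$G$. If $g_1$ is a point fixed by $A$, then $G^\nu=C_G(\la)g_1$. So $G^\nu$ is
irreducible of dimension $\dim G-2n_G(\la)$, and only finitely many such sets
occur. By (a), the action map
$$\psi_\nu\colon\Gamma\times G^\nu\to G$$
is dominant. It is $\Gamma$-equivariant and its source is irreducible. Hence we
may shrink $G_0$, keeping it $\Gamma$-stable, so that for every $\nu\in Y(A)$
all fibres of $\psi_\nu$ over $G_0$ have pure dimension
\begin{equation}   \label{eq:fibre}
  \dim\Gamma-2n_G(\la).
\end{equation}

Let $g\in G_0$ and $S=S_g$. To prove (b), we may move $g$ in its double coset
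and conjugate $\nu$, so that $A$ is a maximal torus of $S$ and $\nu\in Y(A)$.
The fibre $\psi_\nu^{-1}(g)$ is isomorphic to
$$F=\{\gamma\in\Gamma\mid \gamma\nu\gamma^{-1}
   \text{ is a cocharacter of }S\}.$$
Only finitely many cocharacters of $A$ are $\Gamma$-conjugate to $\nu$. Let
$\nu_1=\nu,\nu_2,\ldots,\nu_e$ represent their $S$-classes, and choose
$t\in k^\times$ such that the elements $\nu_i(t)$ are pairwise non-conjugate in
$S$. This excludes only finitely many values of $t$. Then $F$ is the disjoint
union of the sets
$$F_i=\{\gamma\in F\mid\gamma\nu(t)\gamma^{-1}
   \text{ is conjugate in $S$ to }\nu_i(t)\},$$
which are closed because semisimple classes are closed. Moreover
$F_1=S\,C_\Gamma(\nu)$ is irreducible. So $F_1$ is a component of $F$, of
dimension
$$2n_S(\nu)+\dim C_\Gamma(\nu)=2n_S(\nu)+\dim\Gamma-2n_H(\la)-2n_K(\mu).$$
Comparison with \eqref{eq:fibre} proves (b).
\end{proof}

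\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
By Lemma~\ref{lem:sigma} and Theorem~\ref{thm:rule}, the Weyl data determine
$\fa=Y(A)\otimes\QQ$ up to $W_H\times W_K$, and hence the rank of $S$. Take
$A\le S$. By (b), the Weyl data also determine the function $n_S$ on $\fa$. Now
$\dim S=\dim\fa+2\max n_S$, and the union of the reflecting hyperplanes of $S$
is the set where $n_S$ is less than its maximum.

Each element of the Weyl group of $S$ acts on $\fa$ as an element of
$W_H\times W_K$. So the reflections of $S$ are the orthogonal reflections in
these hyperplanes, for any invariant inner product on $\ft_H\times\ft_K$. This
determines the Weyl group. Finally
$$d(H,K)=\dim G-\dim H-\dim K+\dim S,$$
and $G=HK$ if and only if $d(H,K)=0$, by Corollary~\ref{cor:dense}.
\end{proof}

To show that a generic intersection is finite, one therefore never has to
consider unipotent elements:

\begin{cor}   \label{cor:test}
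 Suppose that $n_H(\la)+n_K(\mu)<n_G(\la)$ whenever $\la$ and $\mu$ are
 nontrivial cocharacters of $H$ and $K$ which are conjugate in $G$. Then
 $H\cap gKg^{-1}$ is finite for generic $g\in G$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:rule}(b), the connected reductive group $S_g$ has no
nontrivial cocharacter. So it is trivial.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bases, conjugacy classes and finite groups}   \label{sec:appl}

The \emph{connected base size} $b^0(G,H)$ is the least number of conjugates of
$H$ whose intersection is finite \cite{BGS}.

\begin{cor}   \label{cor:bases}
 Let $H_1,\ldots,H_m$ be reductive subgroups of a connected reductive group
 $G$. Then $G$ acts stably on $G/H_1\times\cdots\times G/H_m$. For generic
 $(g_1,\ldots,g_m)$ the group $\bigcap_i g_iH_ig_i^{-1}$ is reductive, and the
 rank, dimension and Weyl group of its identity component depend only on the
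 inclusions $\ft_{H_i}\subseteq\ft$ and the Weyl groups $W_{H_i}$ and $W$. In
 particular, for reductive $H$, the number $b^0(G,H)$ depends only on
 $\ft_H\subseteq\ft$, $W_H$ and $W$.
\end{cor}

\begin{proof}
Apply Theorems~\ref{thm:main} and~\ref{thm:weyl} to the diagonal subgroup of
$G^m$ and the subgroup $H_1\times\cdots\times H_m$. The last assertion holds
because the generic intersection has the smallest possible dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
Semisimple classes are closed, so $X=C_1\times\cdots\times C_m$ is a closed
irreducible subset of $G^m$. The group $G^m$ is transitive on $X$, so it acts
stably. By Theorem~\ref{thm:restrict}, the generic tuple in $X$ has a closed
orbit under simultaneous conjugation by $G$. Its centralizer is then reductive.
By \cite[Cor.~3.7]{BMR}, a tuple has a closed orbit if and only if the closed
subgroup which it generates is $G$-completely reducible.
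\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
We have $d=d(H,K)\ge1$ by Corollary~\ref{cor:dense}. By the order formula, a
connected linear algebraic group $L$ over $\FF_q$ of rank at most $r$ satisfies
$$(1-q^{-1})^r\le q^{-\dim L}\,|L(\FF_q)|\le(1+q^{-1})^r.$$
The group $S=(H\cap gKg^{-1})^\circ$ is defined over $\FF_q$, and
$\dim S\ge\dim H+\dim K-\dim G+d$. Hence
$$|H(\FF_q)\,g\,K(\FF_q)|\le\frac{|H(\FF_q)|\,|K(\FF_q)|}{|S(\FF_q)|}
  \le q^{\dim G-d}\,\frac{(1+q^{-1})^{2r}}{(1-q^{-1})^{r}}.$$
Now use the lower bound for $|G(\FF_q)|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}   \label{sec:ex}

The first two examples recover known results from the general theorems. The
last two show the limits of those theorems.

\begin{exmp}   \label{ex:maxrank}
Let $H$ and $K$ be connected reductive subgroups containing $T$, with root
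systems $\Phi_H,\Phi_K\subseteq\Phi$. Then
$\dim HK=\dim T+|\Phi_H\cup\Phi_K|$. So by Corollary~\ref{cor:dense} there is a
dense double coset if and only if $\Phi=\Phi_H\cup\Phi_K$, and then $G=HK$.
This happens for instance when $p=2$, $G=\Sp_{2n}$, $H=\SO_{2n}$ and
$K=(\Sp_2)^n$.

It cannot happen when $G$ is simple and $H,K$ are the connected centralizers of
non-central elements $a,b\in T$. Suppose that it does. The span of
$\Phi\setminus\Phi_H$ is nonzero and stable under all reflections, so it is the
whole space. Hence there are non-orthogonal roots $\alpha\notin\Phi_H$ and
$\beta\notin\Phi_K$. Then $\alpha(b)=\beta(a)=1$ and $\alpha\ne\pm\beta$. One
of $\alpha\pm\beta$ is a root, and it is nontrivial on both $a$ and $b$, a
contradiction. This is the semisimple case of the result of \cite{GMT} on
products of centralizers.
\end{exmp}

\begin{exmp}   \label{ex:g2}
In characteristic $0$, the group $G_2$ is transitive on $\SO_7/\SO_6$ with
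stabilizer $\SL_3$. The triple $(\Sp_6,G_2,\SO_6)$ in characteristic $2$ has
the same Weyl data as $(\SO_7,G_2,\SO_6)$. So Theorem~\ref{thm:weyl} gives the
factorization $\Sp_6=G_2\,\SO_6$ of \cite{LSS}, with an intersection of type
$A_2$. Neither of these two subgroups of $\Sp_6$ exists in characteristic $0$.
\end{exmp}

\begin{exmp}   \label{ex:quadric}
Let $p=2$ and let $V$ be the orthogonal module of $\SO_{2n+1}$, $n\ge1$. The
bilinear form associated with the quadratic form $Q$ has a one-dimensional
radical $R$. Each level set of $Q$ maps bijectively onto $V/R$, and the group
is transitive on the nonzero vectors of $V/R$. So the only closed orbits in $V$
are the points of $R$, and the action is not stable. Thus the condition on the
bilinear form in Corollary~\ref{cor:orth} is needed. This is consistent with
Proposition~\ref{prop:top}, since the level sets of $Q$ here have the
cohomology of an affine space.
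\end{exmp}

\begin{exmp}   \label{ex:nonred}
Both subgroups in Corollary~\ref{cor:dense} have to be reductive. Let
$G=\Sp_{2n}$, let $H=\Sp_{2m}\times\Sp_{2n-2m}$ with $0<m<n$, and let $K$ be the
stabilizer of a nonzero vector. The group $H$ has three orbits on nonzero
vectors, so there are three double cosets. One of them is dense, but
$G\ne HK$. This and further examples of the same kind are discussed in
\cite[\S6]{GMT}.
\end{exmp}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
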